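\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\vr}{\varrho}
\newcommand{\vri}{\varrho_\infty}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\vw}{\mathbf{w}}
\newcommand{\vm}{\mathbf{m}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\vz}{\mathbf{z}}
\newcommand{\vc}{\mathbf{c}}
\newcommand{\vV}{\mathbf{V}}
\newcommand{\vphi}{\boldsymbol{\phi}}
\newcommand{\vxi}{\boldsymbol{\xi}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ep}{\varepsilon}
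\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Y}[1]{\langle #1\rangle}

\title{Steady isentropic flow of a viscous fluid past an obstacle at arbitrary Reynolds and Mach numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the stationary Navier--Stokes system with the pressure $a\vr^\gamma$ in a three-dimensional exterior domain with no-slip boundary. If $\gamma$ exceeds a threshold determined by the shape of the obstacle and the ratio of the viscosities, a weak solution exists for every velocity and every positive density at infinity. For all $\gamma>1$, every positive value of the drag is attained by a steady flow. The main new estimate bounds the dissipation weighted by a power of an averaged Bernoulli function.
\end{abstract}

\section{Introduction}

Whether a viscous fluid can flow steadily around a body at any given speed is a classical question of fluid mechanics. For an incompressible fluid in three dimensions, Leray \cite{Ler} showed that it can. We ask the same question for a compressible fluid with density $\vr$ and velocity $\vu$:
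\begin{equation}\label{NS}
\Div(\vr\vu)=0,\qquad \Div(\vr\vu\otimes\vu)+\nabla p(\vr)=\Div\bS(\nabla\vu).
\end{equation}
The pressure is isentropic, $p(\vr)=a\vr^\gamma$ with $a>0$, $\gamma>1$, and
\[
\bS(\nabla\vu)=\mu\Big(\nabla\vu+\nabla^t\vu-\frac23\Div\vu\,\mathbb I\Big)+\lambda\Div\vu\,\mathbb I,\qquad\mu>0,\ \lambda\ge0 .
\]
The fluid fills the exterior $\Omega\subset\R^3$ of an obstacle $K$, and
\begin{equation}\label{BC}
\vu|_{\partial\Omega}=0,\qquad \vu\to\vu_\infty,\quad\vr\to\vri>0\quad\text{as }|x|\to\infty .
\end{equation}
We want no restriction on the Reynolds number $\vri|\vu_\infty|\operatorname{diam}K/\mu$ or on the Mach number $|\vu_\infty|/\sqrt{p'(\vri)}$.

Slow flows past an obstacle were constructed by Padula \cite{Pad} and by Novotn\'y and Padula \cite{NP}. The theory for large data goes back to Lions \cite{Lio}. In bounded domains with fixed walls it covers all $\gamma>1$, see Plotnikov and Weigant \cite{PW}. Unbounded domains are discussed in \cite{Lio} and by Novotn\'y and Stra\v skraba \cite{NS}, but we know of no published existence theorem for \eqref{NS}, \eqref{BC} with $\vu_\infty$ of arbitrary size. The time-dependent exterior problem with a hard-sphere pressure was solved by Ne\v casov\'a, Novotn\'y and Roy \cite{NNR}.

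The difficulty lies in the energy balance. The dissipation is bounded by the power of the drag, which contains the term
\begin{equation}\label{cubic}
\int_\Omega\vr\,\vu\otimes\vu:\nabla\vV ,
\end{equation}
where $\vV$ extends the boundary data. B\v rezina, Feireisl and Novotn\'y \cite{BFN} absorb such a term in the dissipation by means of Hopf's logarithmic cut-off and Hardy's inequality. They need an upper bound on the density, which they obtain from a hard-sphere pressure law, and they identify this term as the obstruction in the isentropic case. The stationary results \cite{FN,GP} for bounded domains use the hard-sphere law as well.

We control \eqref{cubic} without a bound on the density. The starting point is that a fixed wall does no work, while inertia and pressure only transport the Bernoulli function
\[
H=\frac12|\vu|^2+\frac{a\gamma}{\gamma-1}\vr^{\gamma-1}.
\]
Fluid with large $H$ can therefore receive energy only through viscosity. We make this supply a small fraction of the dissipation by using a multiplier that varies slowly in $\log H$, just as Hopf's cut-off varies slowly in the logarithm of the distance. Since $H$ need not be differentiable, we replace it by an average $W$ over the local viscous length. For large $\gamma$ the outcome is
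\[
\int_\Omega W^{\frac1{\gamma-1}}|\nabla\vu|^2\le c\int_\Omega|\nabla\vu|^2 .
\]
The weight is essentially the stagnation density. Its role resembles that of the maximal density in \cite{BFN}, and \eqref{cubic} can be absorbed. This gives existence for all far field data when $\gamma\ge\gamma_0$. The threshold $\gamma_0$ is large. For the remaining $\gamma>1$ we prove existence with the drag prescribed in place of the speed.

Several tools are borrowed. Testing with functions of the head pressure is familiar for incompressible fluids, see Frehse and R\r u\v zi\v cka \cite{FR}. Our viscous length is modelled on Shen's critical radius \cite{She}. The speed is treated as an unknown as in Weinberger's work on steady fall \cite{Wei}. The approximation draws on \cite{FN} and on the congested model of Lions and Masmoudi \cite{LM}. The potential estimates follow \cite{PW}, and the local compactness arguments are those of Lions \cite{Lio}, Feireisl \cite{Fei}, and Novo and Novotn\'y \cite{NN}.

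Section \ref{M} contains the definitions and the main results. The weighted estimate is proved in Section \ref{E} and used in Section \ref{H} to bound the drag. Solutions are constructed in Section \ref{X}. Section \ref{P} completes the proofs, and Section \ref{C} describes what remains open.

\section{Preliminaries, main results}\label{M}

\subsection{Geometry of the physical space}

Let $K$ be the closure of a non-empty bounded open set of class $C^\infty$, and let $\Omega=\R^3\setminus K$ be connected. Set $d(x)=\operatorname{dist}(x,\partial\Omega)$. Fix $d_0\in(0,1)$ so that $d$ is smooth on the closure of $\Sigma=\{x\in\Omega: d<d_0\}$. Hardy's inequality reads
\begin{equation}\label{Hardy}
\int_\Sigma\frac{|\vz|^2}{d^2}\le C\int_\Sigma|\nabla\vz|^2\qquad\text{if }\vz|_{\partial\Omega}=0 .
\end{equation}

\begin{Lemma}\label{John}
There is $C=C(\Omega)$ with the following property. For all $x\in\Omega$ and $r>0$ we have $|\Omega\cap B_r(x)|\ge r^3/C$, and there is a domain $O$ with $\Omega\cap B_r(x)\subset O\subset\Omega\cap B_{Cr}(x)$ such that:
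\begin{itemize}
\item $\|f-(f)_O\|_{L^6(O)}\le C\|\nabla f\|_{L^2(O)}$, where $(f)_O$ is the mean of $f$ over $O$;
\item each $f\in L^2(O)$ of zero mean equals $\Div\vxi$ for some $\vxi\in W^{1,2}_0(O)$ with $\|\nabla\vxi\|_2\le C\|f\|_2$.
\end{itemize}
\end{Lemma}

\begin{proof}
The volume bound is clear. The other two properties hold in any John domain, with $C$ depending only on its John constant \cite{Boj,DRS}. If $B_r(x)\subset\Omega$, take this ball. If not, and $r$ is small, take the part in $\Omega$ of a boundary coordinate cylinder of size comparable to $r$. In the remaining case take $\Omega\cap B_{R_0+2r}(0)$, where $K\subset B_{R_0/2}(0)$. These are John domains with a common constant.
\end{proof}

\subsection{Weak solutions}

Write $\vu_\infty=\sigma\ve$ with $\sigma\ge0$, $|\ve|=1$. We extend $\vr$ and $\vu$ by zero to $K$. A field $\vV\in C^\infty(\R^3;\R^3)$ is an \emph{extension of $\ve$} if $\Div\vV=0$, $\vV=0$ near $K$, and $\vV=\ve$ for large $|x|$. Such fields are given in \eqref{Hopf} below. The \emph{drag} is
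\begin{equation}\label{drag}
F=\int_\Omega\big(\bS(\nabla\vu)-\vr\vu\otimes\vu\big):\nabla\vV .
\end{equation}
By the momentum equation, $F$ does not depend on $\vV$. For a smooth flow it is the $\ve$-component of the force on $K$.

\begin{Definition}[Weak solution]\label{Def}
A pair $(\vr,\vu)$ is a \emph{weak solution} of \eqref{NS}, \eqref{BC} with exponent $s\in(1,2]$ if the following holds.
\begin{itemize}
\item (regularity and far field) $\vr\ge0$, $\vu=0$ in $K$, and
\begin{gather*}
\nabla\vu\in L^2(\R^3),\qquad\vu-\sigma\ve\in L^6(\R^3),\qquad\vr|\vu|^2\in L^s_\loc(\R^3),\\
p(\vr)-p(\vri)\in L^s(\Omega)+L^6(\Omega).
\end{gather*}
\item (equation of continuity) In $\mathcal D'(\R^3)$ we have $\Div(\vr\vu)=0$ and
\begin{equation}\label{ren}
\Div(b(\vr)\vu)+\big(\vr b'(\vr)-b(\vr)\big)\Div\vu=0
\end{equation}
for all $b\in C^1[0,\infty)$ that are constant for large arguments.
\item (momentum equation) The second equation in \eqref{NS} holds in $\mathcal D'(\Omega)$.
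\item (energy inequality)
\begin{equation}\label{EI}
\int_\Omega\bS(\nabla\vu):\nabla\vu\le\sigma F .
\end{equation}
\end{itemize}
\end{Definition}

By convexity, $|\vr-\vri|\le c\,|p(\vr)-p(\vri)|$. Hence the means of $|\vr-\vri|$ and $|\vu-\vu_\infty|$ over $B_1(x)$ tend to zero as $|x|\to\infty$. Also, the left-hand side of \eqref{EI} is at least $\mu\|\nabla\vu\|_2^2$.

\subsection{Main results}

\begin{Theorem}[Prescribed speed]\label{T1}
There is $\gamma_0=\gamma_0(\Omega,\lambda/\mu)<\infty$ such that the following holds for $\gamma\ge\gamma_0$. For all $a>0$, $\vri>0$ and $\vu_\infty\in\R^3$, problem \eqref{NS}, \eqref{BC} has a weak solution with $s=2$.
\end{Theorem}

The threshold is independent of the Reynolds and Mach numbers. It is also independent of the size of $K$, since a dilation only multiplies $\mu$ and $\lambda$ by a common factor.

\begin{Theorem}[Prescribed drag]\label{T2}
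Let $\gamma>1$. For all $a>0$, $\vri>0$, $L>0$ and every unit vector $\ve$, there are $\sigma>0$ and a weak solution with $\vu_\infty=\sigma\ve$ and $F=L$.
\end{Theorem}

Dividing $\vr$ by $(\mu^2/a)^{1/(\gamma+1)}$ and $\vu$ by $\mu(a/\mu^2)^{1/(\gamma+1)}$, we may and do assume $a=\mu=1$. We put $\gamma'=\gamma/(\gamma-1)$ and $\nu=\frac43+\lambda$.

\section{Energy and pressure estimates}\label{E}

In this section $\gamma\ge12$, and $(\vr,\vu)$ is a weak solution with $s=2$ and $\sigma>0$. We write
\[
p=\vr^\gamma,\qquad H=\tfrac12|\vu|^2+\gamma'p^{1/\gamma'},\qquad H_\infty=\tfrac12\sigma^2+\gamma'\vri^{\gamma-1}.
\]
\emph{The constants $C$ depend only on $\Omega$ and $\lambda$.} In particular, they do not depend on $\gamma$, the far field, or the solution.

\subsection{Local energy balance}

Let $\Theta\ge0$ be Lipschitz with bounded support. Since $p$ and $\vr|\vu|^2$ belong to $L^2_\loc(\R^3)$, we may test the momentum equation with $\Theta\vu$. In doing so we replace $\bS$ by $\mathbb A=\nabla\vu+(\frac13+\lambda)\Div\vu\,\mathbb I$, which has the same divergence.

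As $\vr\vu\in L^3_\loc$, the equation of continuity may be tested with $\Theta|\vu|^2\in W^{1,3/2}$. By truncation and dominated convergence, \eqref{ren} holds for $b(z)=z^\gamma$. These two facts give
\[
\int_\Omega\vr\vu\otimes\vu:\nabla(\Theta\vu)=\frac12\int_\Omega\vr|\vu|^2\,\vu\cdot\nabla\Theta,\qquad
\int_\Omega p\Div(\Theta\vu)=\gamma'\int_\Omega p\,\vu\cdot\nabla\Theta .
\]
Consequently,
\begin{equation}\label{LE}
\int_\Omega\Theta|\nabla\vu|^2\le\int_\Omega\vr H\,\vu\cdot\nabla\Theta+C\int_\Omega|\vu||\nabla\vu||\nabla\Theta| .
\end{equation}

\subsection{The viscous length}

Put $\eta(z)=(1+|z|^2)^{-12}$. For $x\in\R^3$ and $r>0$ define
\[
[f](x,r)=r^{-3}\int_\Omega\eta\Big(\frac{y-x}r\Big)f(y)\,dy,\qquad
\cR(x,r)=r\,[p^2]^{\frac1{2\gamma}}\Big([|\vu|^4]^{\frac14}+[p^2]^{\frac1{4\gamma'}}\Big).
\]
The quantity $\cR$ is a local Reynolds number. By H\"older's inequality,
\begin{equation}\label{L3}
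\|\vr\vu\|_{L^3(B_r(x))}\le C\,\cR(x,r).
\end{equation}
We have $|\nabla\eta|\le24\eta$ and $0\le-z\cdot\nabla\eta\le24\eta$. Thus $-3\le r\partial_r\log[f]\le21$ and $r|\nabla_x\log[f]|\le24$ whenever $0\le f\not\equiv0$. Since $\gamma\ge12$, it follows that
\begin{equation}\label{mono}
\frac18\le r\,\partial_r\log\cR\le8,\qquad r\,|\nabla_x\log\cR|\le7 .
\end{equation}
Therefore the equation
\[
\cR(x,\ell(x))=1
\]
defines a smooth function $\ell>0$ with $|\nabla\ell|\le56$.

Set $m=m(x,y)=1+|x-y|/\ell(x)$. The ratio $\eta(z+z')/\eta(z)$ lies between $(1+|z'|)^{-24}$ and $(1+|z'|)^{24}$. Hence $m^{-7}\le\cR(y,\ell(x))\le m^7$, and \eqref{mono} yields
\begin{equation}\label{temp}
m^{-56}\le\ell(y)/\ell(x)\le m^{56}.
\end{equation}

For $x\in\Omega$ we introduce the average
\[
\cA_xf=\frac{[f](x,\ell(x))}{[1](x,\ell(x))}.
\]
The denominator lies between $1/C$ and $C$ by Lemma \ref{John}. The bounds above give an absolute constant $\kappa$ such that
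\begin{equation}\label{comp}
C^{-1}m^{-\kappa}\cA_xf\le\cA_yf\le Cm^{\kappa}\cA_xf\qquad\text{for }f\ge0,\ x,y\in\Omega .
\end{equation}
The $x$-gradient of the kernel of $\cA_x$ has integral zero, and it is bounded by $C/\ell(x)$ times the kernel. Thus, for any number $c$,
\begin{equation}\label{diff}
|\nabla_x\cA_xf|\le C\ell(x)^{-1}\cA_x|f-c| .
\end{equation}

Now define
\begin{gather*}
P(x)=(\cA_xp^2)^{1/2},\qquad U(x)=(\cA_x|\vu|^4)^{1/4},\qquad W=\tfrac12U^2+\gamma'P^{1/\gamma'},\\
g(x)^2=\ell(x)^{-3}\int_\Omega m(x,y)^{-5}|\nabla\vu(y)|^2\,dy,\qquad D_x=\Omega\cap B_{\ell(x)}(x).
\end{gather*}
The definition of $\ell$ gives
\begin{equation}\label{Re1}
C^{-1}\le\ell\,P^{1/\gamma}W^{1/2}\le C .
\end{equation}
We will use two further facts without comment. First, $(f)_{D_x}\le C\cA_xf$ for $f\ge0$. Second, by \eqref{temp} and \eqref{comp}, the values of $\ell,P,U,W,g$ at any point of $D_x$ are comparable with their values at $x$.

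As $|x|\to\infty$, the quantities $[p^2]$ and $[|\vu|^4]$ converge to those of the far field state, locally uniformly in $r$. Hence $\ell$ has a finite positive limit and $W\to H_\infty$. In particular, $W$ is bounded. It is smooth up to $\partial\Omega$.

\begin{Lemma}\label{Schur}
For $f\ge0$ and $0\le\delta\le1/\kappa$,
\begin{equation}\label{sum}
\int_\Omega f\le C\int_\Omega(f)_{D_x}\,dx,\qquad\int_\Omega W^\delta g^2\le C\int_\Omega W^\delta|\nabla\vu|^2 .
\end{equation}
\end{Lemma}

\begin{proof}
If $x,y\in\Omega$ and $|x-y|<\ell(y)/100$, then $y\in D_x$ and $\ell(x)\le2\ell(y)$. Fubini's theorem gives the first inequality.

By \eqref{comp}, $W(x)^\delta\le Cm\,W(y)^\delta$. For the second inequality it therefore suffices to bound $\int_\Omega\ell(x)^{-3}m(x,y)^{-4}dx$ uniformly in $y$. Consider the points $x$ with $2^j\le m<2^{j+1}$ and $2^i\le\ell(x)/\ell(y)<2^{i+1}$. They lie in a ball of radius $2^{i+j+2}\ell(y)$, so they contribute at most $C2^{-j}$. By \eqref{temp}, only indices $|i|\le C(j+1)$ occur. The sum over $i$ and $j\ge0$ converges.
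\end{proof}

\subsection{Pressure estimates at the viscous scale}

\begin{Lemma}\label{osc}
At every $x\in\Omega$,
\begin{gather}
|\nabla W|\le CW^{1/2}g,\qquad\big(|p-P|^2\big)_{D_x}\le Cg^2,\label{o1}\\
\Big(\vr|\vu|\,|H-W|+|\vu||\nabla\vu|\Big)_{D_x}\le CW^{1/2}g .\label{o2}
\end{gather}
\end{Lemma}

\begin{proof}
Fix $x$ and write $\ell=\ell(x)$, $g=g(x)$. For $j\ge0$ let $O_j$ be the domain of Lemma \ref{John} for $r=2^j\ell$. Put $E_j^2=\ell^{-3}\int_{O_j}|\nabla\vu|^2$, so that $\sum_j2^{-5j}E_j^2\le Cg^2$.

By the equation of continuity,
\[
\nabla p=\Div\big(\bS-(\vu-(\vu)_{O_j})\otimes\vr\vu\big).
\]
Test this with $\vxi\in W^{1,2}_0(O_j)$ such that $\Div\vxi=p-(p)_{O_j}$. Lemma \ref{John}, \eqref{L3} and \eqref{mono} give
\[
\|p-(p)_{O_j}\|_{L^2(O_j)}\le C\big(1+\|\vr\vu\|_{L^3(O_j)}\big)\|\nabla\vu\|_{L^2(O_j)}\le C2^{8j}\ell^{3/2}E_j .
\]
The Sobolev inequality gives $\int_{O_j}|\vu-(\vu)_{O_j}|^4\le C2^j\ell^7E_j^4$.

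Let $\bar p$ and $\bar\vu$ be the means over $D_x\subset O_j$. Replacing the means over $O_j$ by these costs a factor $C|O_j|/|D_x|\le C2^{3j}$ in the integrals. Thus
\[
\ell^{-3}\int_{O_j}|p-\bar p|^2\le C2^{19j}E_j^2,\qquad\ell^{-3}\int_{O_j}|\vu-\bar\vu|^4\le C2^{4j}\ell^4E_j^4 .
\]
Outside $O_{j-1}$ the kernel of $\cA_x$ is at most $C2^{-24j}\ell^{-3}$. Summing over $j$, we obtain
\begin{equation}\label{var}
\cA_x|p-\bar p|^2\le Cg^2,\qquad\cA_x|\vu-\bar\vu|^4\le C\ell^4g^4 .
\end{equation}

Note that $\bar p\le CP$ and $|\bar\vu|\le CU$. By \eqref{diff} and \eqref{var},
\[
|\nabla P^2|\le\frac C\ell\cA_x|p^2-\bar p^2|\le\frac{CPg}\ell,\qquad
|\nabla U^4|\le\frac C\ell\cA_x\big||\vu|^4-|\bar\vu|^4\big|\le CU^3g .
\]
Hence $|\nabla W|\le CUg+Cg/(\ell P^{1/\gamma})$. By \eqref{Re1}, this is at most $CW^{1/2}g$.

For $y\in D_x$, Minkowski's inequality, \eqref{comp} and \eqref{var} give $|P(y)-\bar p|\le Cg$ and $|U(y)-|\bar\vu||\le C\ell g$. Using \eqref{var} again,
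\[
\big(|p-P|^2\big)_{D_x}\le Cg^2,\qquad\big(\big||\vu|-U\big|^4\big)_{D_x}\le C\ell^4g^4 .
\]
This proves \eqref{o1}. Finally, the elementary inequality $p^{1/\gamma}|p^{1/\gamma'}-P^{1/\gamma'}|\le|p-P|$ shows that
\[
\vr|H-W|\le\gamma'|p-P|+\tfrac12\vr\,(|\vu|+U)\,\big||\vu|-U\big| .
\]
By H\"older's inequality, the left-hand side of \eqref{o2} is at most $C(Ug+P^{1/\gamma}U^2\ell g)$. One more use of \eqref{Re1} completes the proof.
\end{proof}

\subsection{Weighted dissipation}

\begin{Proposition}\label{weight}
There is $\delta_0=\delta_0(\Omega,\lambda)\in(0,1/\kappa]$ such that, for $0<\delta\le\delta_0$,
\begin{equation}\label{WD}
\int_\Omega W^\delta|\nabla\vu|^2\le2\,(2H_\infty)^\delta\int_\Omega|\nabla\vu|^2 .
\end{equation}
\end{Proposition}

\begin{proof}
Take $\Theta=(W^\delta-(2H_\infty)^\delta)_+$ in \eqref{LE}. This function is Lipschitz, and its support is bounded because $W\to H_\infty$. The field $W\nabla\Theta$ is the gradient of
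\[
\tfrac\delta{1+\delta}\big(W^{1+\delta}-(2H_\infty)^{1+\delta}\big)_+ .
\]
Hence $\int_\Omega\vr W\vu\cdot\nabla\Theta=0$, and we may replace $H$ by $H-W$ in \eqref{LE}. By \eqref{o1}, $|\nabla\Theta|\le C\delta W^{\delta-1/2}g$. Lemma \ref{Schur} and \eqref{o2} now give
\begin{align*}
\int_\Omega\big(W^\delta-(2H_\infty)^\delta\big)|\nabla\vu|^2
&\le C\int_\Omega\big(\vr|\vu||H-W|+|\vu||\nabla\vu|\big)|\nabla\Theta|\\
&\le C\delta\int_\Omega W^\delta g^2\le C_*\delta\int_\Omega W^\delta|\nabla\vu|^2 .
\end{align*}
The last integral is finite since $W$ is bounded. Take $\delta_0=\min\{1/\kappa,1/(2C_*)\}$.
\end{proof}

\section{Extending the far field velocity -- bound on the drag}\label{H}

We use the same Hopf cut-off as \cite{BFN}, see also \cite{Gal}. Let $\chi$ be smooth, with $\chi=1$ on $(-\infty,-1]$ and $\chi=0$ on $[0,\infty)$. For $0<\ep<d_0$ put
\begin{equation}\label{Hopf}
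\vV_\ep=\ve-\operatorname{curl}\Big(\tfrac12\,\chi\big(\ep\log(d/\ep)\big)\,\ve\times x\Big)\ \text{ in }\Omega,\qquad\vV_\ep=0\ \text{ in }K .
\end{equation}
This is an extension of $\ve$. Its gradient vanishes outside $\Sigma$ and satisfies
\begin{equation}\label{Hopf2}
|\nabla\vV_\ep|\le C\ep/d^2,\qquad|\nabla\vV_\ep|\le C_\ep .
\end{equation}

\begin{Proposition}\label{bound}
Let $\gamma\ge\gamma_0:=\max\{12,1+1/\delta_0\}$ and $\vri,\sigma_0>0$. There is $L_0$ such that $F\le L_0$ for every weak solution with $s=2$ and $0<\sigma\le\sigma_0$.
\end{Proposition}

\begin{proof}
Here $c$ may depend on $\Omega,\lambda,\gamma,\vri,\sigma_0$, and $c_\ep$ also on $\ep$. Put
\[
\delta=\frac1{\gamma-1}\le\delta_0,\qquad E=\int_\Omega|\nabla\vu|^2,\qquad\vz=W^{\delta/2}\vu .
\]
By \eqref{o1}, $\big(|\vu|^2|\nabla W|^2\big)_{D_x}\le CW^2g^2$. Hence \eqref{Hardy}, \eqref{sum}, \eqref{WD} and \eqref{o1} yield
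\begin{equation}\label{zz}
\int_\Sigma\frac{|\vz|^2}{d^2}\le C\int_\Omega W^\delta\big(|\nabla\vu|^2+g^2\big)\le cE,\qquad\int_\Omega|p-P|^2\le CE .
\end{equation}

Split $\Sigma$ into $\Sigma_1=\Sigma\cap\{\ell<1\}$ and $\Sigma_2=\Sigma\cap\{\ell\ge1\}$. We have
\[
\vr\le P^{1/\gamma}+|p-P|^{1/\gamma}\le W^\delta+|p-P|^{1/\gamma}.
\]
Therefore \eqref{drag}, \eqref{Hopf2} and \eqref{zz} give
\begin{equation}\label{FF}
F\le c_\ep E^{1/2}+c\,\ep E+c_\ep\int_{\Sigma_1}|p-P|^{1/\gamma}|\vu|^2+c_\ep\int_{\Sigma_2}\vr|\vu|^2 .
\end{equation}

If $D_x$ meets $\Sigma_1$, then $\ell(x)\le C$, so $x$ lies in a fixed bounded set. Since $(|\vu|^4/W^2)_{D_x}\le C$, the first inequality in \eqref{sum} shows that $\int_{\Sigma_1}|\vu|^4/W^2\le C$. Moreover, $|\vu|^2=|\vz|^{2/\gamma'}(|\vu|^2/W)^{1/\gamma}$. By H\"older's inequality and \eqref{zz},
\[
\int_{\Sigma_1}|p-P|^{1/\gamma}|\vu|^2\le\Big(\int_\Omega|p-P|^2\Big)^{\frac1{2\gamma}}\Big(\int_\Sigma|\vz|^2\Big)^{\frac1{\gamma'}}\Big(\int_{\Sigma_1}\frac{|\vu|^4}{W^2}\Big)^{\frac1{2\gamma}}\le cE^{1-\frac1{2\gamma}} .
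\]

The set $\Sigma_2$ is covered by at most $C$ unit balls with centres $x_i\in\Sigma_2$, and $\cR(x_i,1)\le1$. By \eqref{L3} and \eqref{Hardy},
\[
\int_{\Sigma_2}\vr|\vu|^2\le\|\vr\vu\|_{L^3(\Sigma_2)}\|\vu\|_{L^{3/2}(\Sigma)}\le CE^{1/2}.
\]

Finally, $E\le\sigma_0F$ by \eqref{EI}. Fix $\ep$ with $c\,\ep\sigma_0\le\frac12$. Then \eqref{FF} becomes $F\le c\,(F^{1/2}+F^{1-1/(2\gamma)})$, which bounds $F$.
\end{proof}

\section{Flows with limited speed and drag}\label{X}

From now on $\gamma>1$ is arbitrary, and constants may depend on all the data.

\begin{Proposition}\label{alt}
Let $\vri,\sigma_0,L>0$ and $|\ve|=1$. There is a weak solution with speed $\sigma\in(0,\sigma_0]$ such that either $F=L$, or $\sigma=\sigma_0$ and $F\le L$. If $\gamma>4$, it has exponent $s=2$.
\end{Proposition}

Let $\Pr$ be the projection of $\R$ onto $[0,\sigma_0]$. It suffices to find a weak solution with
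\begin{equation}\label{proj}
\sigma=\Pr(\sigma+L-F).
\end{equation}
Indeed, $\sigma=0$ would give $\vu=0$ by \eqref{EI}, and then $F=0$, contrary to \eqref{proj}. For $\sigma>0$, relation \eqref{proj} is the stated alternative.

\subsection{Auxiliary results}

We use the lemma of DiPerna and Lions \cite{DL} in the following form. If $r$ is bounded, $\vu\in W^{1,2}_\loc$ and $\Div(r\vu)=f\in L^1_\loc$, then for $b\in C^1$
\begin{equation}\label{DPL}
\Div(b(r)\vu)+(rb'(r)-b(r))\Div\vu=b'(r)f .
\end{equation}
When $f=0$, functions $b$ that behave like $z\log z$ at zero are admitted by approximation. The same applies to \eqref{ren}.

\begin{Lemma}\label{press}
Let $1<s\le2$, $\pi\in L^s+L^6$, and $\nabla\pi=\Div\mathbb M+\mathbf f$ in $\Omega$. Then
\[
\|\pi\|_{L^s+L^6}\le C\big(\|\mathbb M\|_{L^s+L^6}+\|\mathbf f\|_{L^{3/2}+L^2}\big).
\]
\end{Lemma}

\begin{proof}
Fix $\chi\in C_c^\infty(B_{R_0}(0))$ equal to one near $K$. Let $\mathcal B$ be Bogovskii's right inverse of the divergence on $\Omega\cap B_{R_0}(0)$. It maps $L^r$ functions of zero mean boundedly into $W^{1,r}_0$ for $1<r<\infty$, see \cite{Gal}. For $h\in C^\infty_c(\Omega)$ put
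\[
\vphi=(1-\chi)\nabla\Delta^{-1}h+\mathcal B\big[\Div(\chi\nabla\Delta^{-1}h)\big].
\]
Then $\Div\vphi=h$ and $\vphi|_{\partial\Omega}=0$. The Calder\'on--Zygmund and Sobolev inequalities give
\[
\|\nabla\vphi\|_{L^{s'}\cap L^{6/5}}+\|\vphi\|_{L^2\cap L^3}\le C\|h\|_{L^{s'}\cap L^{6/5}} .
\]
Since $\vphi=O(|x|^{-2})$, cutting it off at a large radius produces an error that tends to zero in these norms. So $\vphi$ is an admissible test field, and the claim follows by duality.
\end{proof}

\begin{Lemma}\label{flux}
Let $1<r<\infty$. Suppose that $G_n$ is bounded in $L^r_\loc(\Omega)$ and $\Delta G_n=-\Div\vc_n$, with $\vc_n$ precompact in $W^{-1,r}_\loc(\Omega)$. Then $G_n$ is precompact in $L^r_\loc(\Omega)$.
\end{Lemma}

\begin{proof}
For $\chi\in C_c^\infty(\Omega)$, the sequence $(1-\Delta)(\chi G_n)$ is precompact in $W^{-2,r}(\R^3)$.
\end{proof}

The next lemma shows that density oscillations cannot enter from infinity. For a Young measure $\mathcal Y_x$ on $[0,\infty)$, with $\mathcal Y_x$ the Dirac mass at zero for $x\in K$, we write $\Y f=\int f(z)\,d\mathcal Y_x(z)$ and
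\[
\vr=\Y z,\qquad\zeta=\Y{z\log z}-\vr\log\vr,\qquad Q=\Y{(z^\gamma-\vr^\gamma)(z-\vr)} .
\]

\begin{Lemma}\label{dirac}
Suppose that $\vu-\sigma\ve\in L^6$, that $\{\vr<\vri/2\}$ has finite measure, that $\zeta\vu\in L^1+L^\infty$, and that
\begin{equation}\label{defect}
\nu\Div(\zeta\vu)+Q\le0\quad\text{in }\mathcal D'(\R^3).
\end{equation}
Then $\mathcal Y_x$ is a Dirac mass for a.a.\ $x$.
\end{Lemma}

\begin{proof}
For $z\ge0$ and $r>0$,
\[
z\log(z/r)-z+r\le(z-r)^2/r\le r^{-\gamma}(z^\gamma-r^\gamma)(z-r).
\]
Thus $0\le\zeta\le\vr^{-\gamma}Q$, and so $|\zeta\vu|\le CQ$ outside a set of finite measure. On that set $\zeta\vu$ is integrable. Hence $|\zeta\vu|\le CQ+f$ with $f\in L^1(\R^3)$.

Since $\zeta\vu\in L^1+L^\infty$, we may test \eqref{defect} with $\varphi=\exp(-\beta\sqrt{1+|x|^2})$, $\beta>0$. This gives
\[
\int Q\varphi\le\nu\beta\int|\zeta\vu|\varphi\le C\beta\int Q\varphi+\nu\beta\|f\|_1,
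\]
where the middle term is finite. Letting $\beta\to0$, we obtain $Q=0$.
\end{proof}

\subsection{Approximate flows with bounded density}

\begin{Lemma}\label{cong}
For each $k>\vri$ there are $\vr,\vu,\sigma$ and a function $\omega\ge0$ with $0\le\vr\le k$ and $(k-\vr)\omega=0$. They satisfy \eqref{proj} and Definition \ref{Def} with $s=2$, where $p(\vr)$ is replaced by $\vr^\gamma+\omega$.
\end{Lemma}

\begin{proof}
\emph{Step 1: the regularized system.} Fix an extension $\vV$ of $\ve$. For $0<\ep<\vri/2$ put
\[
T(z)=\min\{z_+,k\},\qquad\pi_\ep(z)=\max\{T(z),\ep\}^\gamma-\vri^\gamma+(z-k)_+/\ep .
\]
For large $R$, let $\Omega_R=\Omega\cap B_R(0)$. Let $X$ be the space of functions in $W^{1,2}(\Omega_R)$ that vanish for $|x|=R$. The unknowns are $\vr-\vri\in X$, $\vv\in W^{1,2}_0(\Omega_R)$ and $\sigma\in\R$. We write
\[
\vu=\sigma\vV+\vv,\qquad\vm=T(\vr)\vu,\qquad(\vv,\vphi)_\bS=\int\bS(\nabla\vv):\nabla\vphi,\qquad\|\vv\|_\bS^2=(\vv,\vv)_\bS .
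\]
For $t\in[0,1]$ we require, for all $\varphi\in X$ and $\vphi\in W^{1,2}_0(\Omega_R)$,
\begin{gather}
\ep\int\big(\nabla\vr\cdot\nabla\varphi+(\vr-\vri)\varphi\big)=t\int\vm\cdot\nabla\varphi,\label{a1}\\
\begin{split}
(\vv,\vphi)_\bS={}&t\int\Big(\pi_\ep(\vr)\Div\vphi+\tfrac12(\vm\cdot\nabla\vphi)\cdot\vv-\tfrac12(\vm\cdot\nabla\vv)\cdot\vphi\Big)\\
&-t\sigma\Big((\vV,\vphi)_\bS+\int(\vm\cdot\nabla\vV)\cdot\vphi\Big),
\end{split}\label{a2}\\
\sigma=t\Pr(\sigma+L-\tilde F),\qquad\tilde F=(\vu,\vV)_\bS-\int(\vm\cdot\nabla\vV)\cdot\vv .\label{a3}
\end{gather}
The function $T$ is bounded, and both $T$ and $\pi_\ep$ are Lipschitz. By the Lax--Milgram and Rellich theorems, this is a fixed point problem for $t$ times a continuous compact map.

Testing \eqref{a1} with $\min\{\vr,0\}$ shows that $\vr\ge0$. Next, let $h$ be non-decreasing, Lipschitz and piecewise $C^1$, with $h(\vri)=0$. Put $\psi_h(z)=\int_{\vri}^zTh'$ and $b_h=Th-\psi_h$. For smooth $\varphi\ge0$, the test function $\varphi h(\vr)$ gives
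\begin{equation}\label{a4}
\begin{split}
&\ep\int\Big(\big(h'(\vr)|\nabla\vr|^2+(\vr-\vri)h(\vr)\big)\varphi+h(\vr)\nabla\vr\cdot\nabla\varphi\Big)\\
&\qquad=t\int\Big(b_h(\vr)\vu\cdot\nabla\varphi-\psi_h(\vr)\Div\vu\;\varphi\Big).
\end{split}
\end{equation}
Take $\varphi=1$, first with $h(z)=z-\vri$ and then with $h'=\pi_\ep'/T$. We obtain
\[
\ep\|\vr-\vri\|_{W^{1,2}}\le k\|\Div\vv\|_2,\qquad t\int\pi_\ep(\vr)\Div\vv\le0 .
\]
Thus \eqref{a2} with $\vphi=\vv$ yields
\begin{equation}\label{a5}
\|\vv\|_\bS^2\le t\sigma\big(\tilde F-2(\vV,\vv)_\bS-\sigma\|\vV\|_\bS^2\big).
\end{equation}
By \eqref{a3}, $0\le\sigma\le\sigma_0$, and $\tilde F\le L$ if $\sigma>0$. So $\|\nabla\vv\|_2$ is bounded independently of $t,R,\ep,k$. The Leray--Schauder theorem provides a solution for $t=1$. For this solution, \eqref{a5} reads $\|\vu\|_\bS^2\le\sigma\tilde F$.

Let $R\to\infty$, using the bounds just obtained and local compactness. We get $(\vr_\ep,\vv_\ep,\sigma_\ep)$ on $\Omega$, with $\vr_\ep-\vri\in W^{1,2}(\Omega)$ and $\vv_\ep\in L^6$. It satisfies \eqref{a1}--\eqref{a4} with $t=1$ for test functions of bounded support, as well as $\|\vu_\ep\|^2_\bS\le\sigma_\ep\tilde F_\ep$.

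\medskip
\emph{Step 2: the limit $\ep\to0$.} Equation \eqref{a2} means that
\[
\nabla\pi_\ep(\vr_\ep)+\vc_\ep=\Div\bS(\nabla\vu_\ep),\qquad
\vc_\ep=\tfrac12\vm_\ep\cdot\nabla\vv_\ep+\tfrac12\Div(\vv_\ep\otimes\vm_\ep)+\sigma_\ep\vm_\ep\cdot\nabla\vV .
\]
We have $|\vm_\ep|\le C(1+|\vv_\ep|)$ and $\pi_\ep(\vr_\ep)\in L^2(\Omega)$. By Lemma \ref{press}, $\pi_\ep(\vr_\ep)$ is bounded in $L^2+L^6$. Hence $\omega_\ep=(\vr_\ep-k)_+/\ep$ and $\vr_\ep$ are bounded in $L^2_\loc(\overline\Omega)$. Now \eqref{a4} with $h(z)=z-\vri$ and a squared cut-off function bounds $\sqrt\ep\,\nabla\vr_\ep$ in $L^2_\loc(\overline\Omega)$.

Pass to a subsequence such that $\sigma_\ep\to\sigma$, $\vu_\ep\rightharpoonup\vu$ in $W^{1,2}_\loc$, $\omega_\ep\rightharpoonup\omega$ in $L^2_\loc$, and $r_\ep=T(\vr_\ep)$ generates a Young measure with barycentre $\vr$. Then \eqref{a1} gives $\Div(\vr\vu)=0$ in $\R^3$, and \eqref{ren} follows from \eqref{DPL}. Since $(\vri-r_\ep)_+\le C|\pi_\ep(\vr_\ep)|$ in $\Omega$, the set $\{\vr<\vri/2\}$ has finite measure.

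Testing \eqref{a1} with $\vv_\ep\cdot\vphi$ shows that
\[
\Div(\vv_\ep\otimes\vm_\ep)-\vm_\ep\cdot\nabla\vv_\ep\to0\quad\text{in }W^{-1,6/5}_\loc(\Omega).
\]
This has two consequences. First, $\vc_\ep\to\Div(\vr\vu\otimes\vu)$ in distributions. Second, $\vc_\ep$ is precompact in $W^{-1,6/5}_\loc$, because $\vm_\ep\cdot\nabla\vu_\ep$ is bounded in $L^{3/2}_\loc$. By Lemma \ref{flux}, the effective flux $\pi_\ep(\vr_\ep)-\nu\Div\vu_\ep$ converges strongly in $L^1_\loc(\Omega)$. Multiplying it by $r_\ep$ and using $r_\ep\omega_\ep=k\omega_\ep$, we find
\[
\nu\,r_\ep\Div\vu_\ep\rightharpoonup\nu\vr\Div\vu+Q+(k-\vr)\omega .
\]

Use \eqref{a4} with $h(z)=\log\frac{T(z)+\beta}{\vri+\beta}$. Drop the non-negative terms on the left, and let first $\ep\to0$ and then $\beta\to0$. As $\beta\to0$, we have $\psi_h\to T-\vri$ and $b_h\to b\circ T$ uniformly, where $b(z)=z\log(z/\vri)-z+\vri$. Subtracting \eqref{ren} for this $b$, we obtain
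\[
\nu\Div(\zeta\vu)+Q+(k-\vr)\omega\le0\quad\text{in }\mathcal D'(\R^3).
\]
Here $\zeta$ is bounded, so Lemma \ref{dirac} applies. Thus $r_\ep\to\vr$ strongly and $\zeta=Q=0$. The inequality then gives $(k-\vr)\omega=0$, and the limit pressure is $\vr^\gamma+\omega$.

Finally, $\tilde F_\ep\to F$, because $\int\vr\vu\cdot\nabla|\vV|^2=0$. Hence \eqref{proj} and \eqref{EI} hold.
\end{proof}

\subsection{Estimates independent of the density bound}

Fix $q\in(1,\gamma)$ with $q\le4$, taking $q=4$ if $\gamma>4$. Put $s=3q/(q+2)\in(1,2]$, and choose $\alpha\in(0,1)$ with $q(3-\alpha)<2\gamma$. For a solution given by Lemma \ref{cong}, set
\[
\pi=\vr^\gamma+\omega-\vri^\gamma,\qquad M=1+\|\pi\|_{L^s+L^6},\qquad\Lambda^\gamma=\sup_{y\in\R^3}\int_{B_1(y)}\frac{\vr^\gamma}{|x-y|^\alpha}\,dx .
\]
Both $M$ and $\Lambda$ are finite. We show that they are bounded independently of $k$. Recall that $\|\nabla\vu\|_2^2\le\sigma_0L$. Thus $\vw=\vu-\sigma\ve$ is bounded in $L^6(\R^3)$.

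\medskip
\emph{A weighted Sobolev inequality.} Let $\Psi_0=(1-\Delta)^{-1}\vr^q$. The kernel of this operator is $e^{-|x|}/(4\pi|x|)$. By H\"older's inequality and the choice of $\alpha$, we have $0\le\Psi_0\le C\Lambda^q$. Put $\Psi=\Psi_0+\|\Psi_0\|_\infty$. Then $(1-\Delta)\Psi\ge\vr^q$, and $\nabla\Psi\cdot\nabla(f^2/\Psi)\le|\nabla f|^2$. Testing with $f^2/\Psi$, and then applying H\"older's inequality, we get
\begin{equation}\label{trace}
\int\vr^qf^2\le C\Lambda^q\|f\|_{W^{1,2}}^2,\qquad\|\vr f^2\|_s\le C\Lambda\|f\|^2_{W^{1,2}}\qquad\text{for }f\in W^{1,2}(\R^3).
\end{equation}

\emph{A potential estimate.} We use test fields of the type introduced in \cite{PW}. Fix $r_0=\min\{d_0/4,(1-\alpha)/8\}$. For $y\in\overline\Omega$, let $\chi$ be a cut-off function supported in $B_{2r_0}(y)$ and equal to one on $B_{r_0}(y)$. If $d(y)\le2r_0$, define for $0<\beta<1$
\[
\vxi=\chi\sum_\pm t_\pm\theta_\pm\nabla d,\qquad t_\pm=d(x)\pm d(y),\qquad\theta_\pm=\big(|t_\pm|+|x-y|^2+\beta\big)^{-\alpha}.
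\]
This field is Lipschitz and vanishes on $\partial\Omega$. Moreover,
\[
\nabla\vxi=\chi\sum_\pm\theta_\pm\,\nabla d\otimes\big(a_\pm\nabla d+b_\pm(x-y)\big)+O(1),\qquad1-\alpha\le a_\pm\le1,\quad|b_\pm|\le2 .
\]
Since $\theta_\pm|x-y|^2\le C$, Young's inequality gives
\[
\vu\otimes\vu:\nabla\vxi\ge-C|\vu|^2,\qquad\Div\vxi\ge\tfrac{1-\alpha}2\chi\theta_--C .
\]
In normal coordinates, $\|\nabla\vxi\|_2^2$ is bounded in terms of a local integral of $(|t|+|x'|^2)^{-2\alpha}$ over $(t,x')\in\R\times\R^2$. This integral is finite because $\alpha<1$. Also, $\theta_-\ge(2|x-y|+\beta)^{-\alpha}$.

If $d(y)>2r_0$, keep only the term with the minus sign, and replace $d$ by the coordinate $x_1$. The same bounds hold. A point $y\in K$ is replaced by a nearest point of $\partial\Omega$, which at most doubles its distance to any $x\in\Omega$.

Test the momentum equation with $\vxi$ and let $\beta\to0$. Using \eqref{trace} for cut-offs of $|\vu|$, we obtain
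\[
\Lambda^\gamma\le C+C\sup_y\int_{\Omega\cap B_2(y)}\big(\vr^\gamma+\omega+\vr|\vu|^2\big)\le C(M+\Lambda).
\]
Hence $\Lambda\le CM^{1/\gamma}$.

\medskip
\emph{The global pressure estimate.} We have $\nabla\pi=\Div(\bS-\vw\otimes\vr\vu)$. The function $f=(2|\vw|-1)_+$ is bounded in $W^{1,2}(\R^3)$. Since $\vr\le\vri+|\pi|^{1/\gamma}$, Young's inequality gives, for any $\beta>0$,
\[
\vr|\vw||\vu|\le C\vr f^2+C\vr\min\{|\vw|,1\}\le C\vr f^2+\beta|\pi|+C_\beta|\vw| .
\]
Choose $\beta$ small and apply Lemma \ref{press} and \eqref{trace}. This yields $M\le C(1+\Lambda)\le CM^{1/\gamma}$. Therefore
\begin{equation}\label{unif}
M+\Lambda\le C\quad\text{uniformly in }k .
\end{equation}

\subsection{Removing the density bound}

Denote the solutions of Lemma \ref{cong} by $(\vr_k,\vu_k,\sigma_k,\omega_k)$. By \eqref{trace} and \eqref{unif}, the functions $\vr_k^\gamma$, $\omega_k$ and $\vr_k|\vu_k|^2$ are bounded in $L^s_\loc(\overline\Omega)$. Since $\omega_k$ vanishes outside $\{\vr_k=k\}$, it tends to zero in $L^1_\loc(\overline\Omega)$.

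Along a subsequence, $\sigma_k\to\sigma$, $\vu_k\to\vu$ weakly in $W^{1,2}_\loc$ and a.e., and $\vr_k$ generates a Young measure with barycentre $\vr$. By Egorov's theorem, $\vr_k\vu_k$ and $\vr_k\vu_k\otimes\vu_k$ converge weakly to $\vr\vu$ and $\vr\vu\otimes\vu$. So the limit satisfies \eqref{proj} and Definition \ref{Def}, with two exceptions: the pressure is $\Y{z^\gamma}$, and \eqref{ren} is not yet known. We prove \eqref{ren} and then verify the hypotheses of Lemma \ref{dirac}.

\medskip
\emph{The effective flux.} Let $\vu_k^\beta$ be the mollification of $\vu_k$ at scale $\beta$, and write
\[
\Div(\vr_k\vu_k\otimes\vu_k)=\vr_k\vu_k\cdot\nabla\vu_k^\beta+\Div\big((\vu_k-\vu_k^\beta)\otimes\vr_k\vu_k\big).
\]
For fixed $\beta$, the first term is bounded in $L^s_\loc$. By \eqref{trace}, the tensor in the second term is bounded in $L^s_\loc$, uniformly in $k$ and $\beta$. It is also small in $L^1_\loc$, since on each ball $B$
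\[
\int_B\vr_k|\vu_k-\vu_k^\beta|^2\le\Big(\int_B\vr_k^q|\vu_k-\vu_k^\beta|^2\Big)^{\frac1q}\|\vu_k-\vu_k^\beta\|_{L^2(B)}^{2-\frac2q}\le C\beta^{2-\frac2q}.
\]
Hence the convective term is precompact in $W^{-1,r}_\loc$ for $1<r<s$. By Lemma \ref{flux}, $\vr_k^\gamma+\omega_k-\nu\Div\vu_k$ converges strongly in $L^1_\loc(\Omega)$.

Let $T_j(z)=jT_1(z/j)$, where $T_1$ is smooth and concave, $T_1(z)=z$ for $z\le1$, and $T_1$ is constant for $z\ge3$. Put $t_j=\Y{T_j}$. Then
\begin{equation}\label{evf}
\nu\,T_j(\vr_k)\Div\vu_k\rightharpoonup\nu t_j\Div\vu+Q_j,\qquad Q_j=\Y{z^\gamma T_j}-\Y{z^\gamma}t_j .
\end{equation}
By Jensen's inequality,
\begin{equation}\label{Qj}
Q_j\ge\Y{(z^\gamma-\vr^\gamma)(T_j(z)-T_j(\vr))}\ge\Y{|T_j(z)-T_j(\vr)|^{\gamma+1}} .
\end{equation}
On the other hand, $Q_j$ is the weak limit of $\nu(T_j(\vr_k)-T_j(\vr))\Div(\vu_k-\vu)$. The Cauchy--Schwarz inequality therefore gives Feireisl's bound on the oscillation defect:
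\begin{equation}\label{odm}
\sup_j\int_B\Y{|T_j(z)-T_j(\vr)|^{\gamma+1}}<\infty\quad\text{for each ball }B\subset\R^3 .
\end{equation}

\emph{Renormalization.} Passing to the limit in \eqref{ren} with $b=T_j$, we get $\Div(t_j\vu)=f_j$. Here $f_j$ is the weak limit of $(T_j(\vr_k)-\vr_kT_j'(\vr_k))\Div\vu_k$. Let $b\in C^1$ be constant on $[n,\infty)$. Then
\[
\int_B|b'(t_j)f_j|\le C\Big(\int_{B\cap\{t_j\le n\}}\Y{T_j^2\,1_{z\ge j}}\Big)^{1/2}.
\]
As $j\to\infty$, we have $\int_B\Y{T_j1_{z\ge j}}\to0$. By \eqref{odm}, $\int_{B\cap\{t_j\le n\}}\Y{T_j^{\gamma+1}}$ stays bounded. Since $\gamma+1>2$, interpolation shows that $b'(t_j)f_j\to0$ in $L^1_\loc$. Apply \eqref{DPL} to $t_j$, and use that $t_j\to\vr$ a.e. This proves \eqref{ren} for $(\vr,\vu)$.

\medskip
\emph{Strong convergence.} The function $L_j(z)=z\int_1^zT_j(y)y^{-2}dy$ is affine for large $z$ and satisfies $zL_j'-L_j=T_j$. Use it in \eqref{ren}, both for $\vr_k$ and for $\vr$. With $\zeta_j=\Y{L_j}-L_j(\vr)$, relation \eqref{evf} gives
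\[
\nu\Div(\zeta_j\vu)+Q_j=\nu\,(T_j(\vr)-t_j)\Div\vu\quad\text{in }\mathcal D'(\R^3).
\]
By \eqref{odm}, the right-hand side tends to zero in $L^1_\loc$. Since $L_j''=T_j'/z$ increases to $1/z$, we have $0\le\zeta_j\uparrow\zeta$. The middle term of \eqref{Qj} increases to $Q$. Hence \eqref{defect} holds, provided $\zeta\vu\in L^1_\loc$.

With $f=(2|\vu-\sigma\ve|-1)_+\in W^{1,2}(\R^3)$, we have
\[
|\zeta\vu|\le C(1+\Y{z^q})(1+f^2).
\]
Here $\Y{z^q}f^2\in L^1$ by \eqref{trace}, and $\Y{z^q}\le1+\Y{z^\gamma}\in L^1+L^\infty$ by \eqref{unif}. So $\zeta\vu\in L^1+L^\infty$. Finally, $(\vri-\vr_k)_+\le C|\pi_k|$ in $\Omega$, so the set $\{\vr<\vri/2\}$ has finite measure.

Lemma \ref{dirac} now shows that $\Y{z^\gamma}=\vr^\gamma$. This proves Proposition \ref{alt}. \qed

\section{Proof of the main results}\label{P}

\begin{proof}[Proof of Theorem \ref{T1}]
If $\vu_\infty=0$, the constant state is a solution. Otherwise put $\sigma_0=|\vu_\infty|$ and $\ve=\vu_\infty/\sigma_0$. Take $\gamma_0$ and $L_0$ from Proposition \ref{bound}, and apply Proposition \ref{alt} with $L>L_0$. The resulting solution has $s=2$, so $F\le L_0<L$. Hence $\sigma=\sigma_0$.
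\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Every weak solution satisfies
\[
\sigma^2|K|^{1/3}\le\|\vu-\sigma\ve\|_{L^6(\R^3)}^2\le C_S\|\nabla\vu\|_2^2\le C_S\,\sigma F,
\]
where $C_S$ is the Sobolev constant. Apply Proposition \ref{alt} with $\sigma_0>C_S|K|^{-1/3}L$. Since $F\le L$, we have $\sigma<\sigma_0$. Hence $F=L$.
\end{proof}

\section{Concluding remarks}\label{C}

We have not computed $\gamma_0$, and the value produced by the proof is far above the adiabatic exponents of gases. For $1<\gamma<\gamma_0$, existence at an arbitrary prescribed speed remains open. The essential restriction is that the exponent $1/(\gamma-1)$ of the stagnation density must not exceed the exponent $\delta_0$ of Proposition \ref{weight}.

For these smaller exponents, Proposition \ref{alt} identifies the only possible obstruction. If there is no weak solution with speed $\sigma_0$, then every positive value of the drag, however large, is attained by a steady flow with speed less than $\sigma_0$. Any a priori bound on the drag at bounded speeds would therefore extend the existence statement of Theorem \ref{T1} to the exponent in question.

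\begin{thebibliography}{99}\small

\bibitem{Boj} B. Bojarski, Remarks on Sobolev imbedding inequalities, Lecture Notes in Math. 1351, Springer, 1988, 52--68.

\bibitem{BFN} J. B\v rezina, E. Feireisl, A. Novotn\'y, Globally bounded trajectories for the barotropic Navier--Stokes system with general boundary conditions, arXiv preprint, July 2020.

\bibitem{DRS} L. Diening, M. R\r u\v zi\v cka, K. Schumacher, A decomposition technique for John domains, Ann. Acad. Sci. Fenn. Math. 35 (2010), 87--114.

\bibitem{DL} R. J. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, Invent. Math. 98 (1989), 511--547.

\bibitem{Fei} E. Feireisl, On compactness of solutions to the compressible isentropic Navier--Stokes equations when the density is not square integrable, Comment. Math. Univ. Carolin. 42 (2001), 83--98.

\bibitem{FN} E. Feireisl, A. Novotn\'y, Stationary solutions to the compressible Navier--Stokes system with general boundary conditions, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1457--1475.

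\bibitem{FR} J. Frehse, M. R\r u\v zi\v cka, On the regularity of the stationary Navier--Stokes equations, Ann. Scuola Norm. Sup. Pisa 21 (1994), 63--95.

\bibitem{Gal} G. P. Galdi, An Introduction to the Mathematical Theory of the Navier--Stokes Equations. Steady-State Problems, 2nd ed., Springer, 2011.

\bibitem{GP} Z. Guo, M. Pokorn\'y, Steady compressible Navier--Stokes--Fourier system with general temperature dependent viscosities and hard sphere pressure law, arXiv:2606.04809.

\bibitem{Ler} J. Leray, \'Etude de diverses \'equations int\'egrales non lin\'eaires et de quelques probl\`emes que pose l'hydrodynamique, J. Math. Pures Appl. 12 (1933), 1--82.

\bibitem{Lio} P.-L. Lions, Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models, Oxford University Press, 1998.

\bibitem{LM} P.-L. Lions, N. Masmoudi, On a free boundary barotropic model, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 16 (1999), 373--410.

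\bibitem{NNR} \v S. Ne\v casov\'a, A. Novotn\'y, A. Roy, Compressible Navier--Stokes system with the hard sphere pressure law in an exterior domain, arXiv:2202.02663.

\bibitem{NN} S. Novo, A. Novotn\'y, On the existence of weak solutions to the steady compressible Navier--Stokes equations when the density is not square integrable, J. Math. Kyoto Univ. 42 (2002), 531--550.

\bibitem{NP} A. Novotn\'y, M. Padula, Physically reasonable solutions to steady compressible Navier--Stokes equations in 3D-exterior domains ($v_\infty\ne0$), Math. Ann. 308 (1997), 439--489.

\bibitem{NS} A. Novotn\'y, I. Stra\v skraba, Introduction to the Mathematical Theory of Compressible Flow, Oxford University Press, 2004.

\bibitem{Pad} M. Padula, On the exterior steady problem for the equations of a viscous isothermal gas, Comment. Math. Univ. Carolin. 34 (1993), 275--293.

\bibitem{PW} P. I. Plotnikov, W. Weigant, Steady 3D viscous compressible flows with adiabatic exponent $\gamma\in(1,\infty)$, arXiv:1312.5829.

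\bibitem{She} Z. Shen, $L^p$ estimates for Schr\"odinger operators with certain potentials, Ann. Inst. Fourier 45 (1995), 513--546.

\bibitem{Wei} H. F. Weinberger, On the steady fall of a body in a Navier--Stokes fluid, Proc. Sympos. Pure Math. 23 (1973), 421--439.

\end{thebibliography}

\end{document}
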